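\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\SP}{\ensuremath{\llbracket SP\rrbracket}}
\newcommand{\HP}{\ensuremath{\llbracket HP\rrbracket}}
\newcommand{\mF}{\mathcal{F}}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Transonic shocks and Mach reflections of large amplitude]{On Transonic Shocks and Mach Reflections of Large Amplitude for Steady Euler Flows in a Nozzle with Prescribed Receiver Pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study steady solutions of the 2-D full Euler system which enter a nozzle with a uniform supersonic state and leave it as a subsonic jet, bounded by gas at a prescribed receiver pressure. No smallness assumption is made and no background solution is used. For a flat nozzle, a transonic shock solution exists if and only if the receiver pressure exceeds the sonic pressure of the shock polar and does not exceed the pressure behind the normal shock. Below the latter value, every solution has a strictly convex shock front attached to the two lips. For a nozzle with a converging end, we construct global Mach reflections for an explicit range of wall angles, wall lengths and receiver pressures. The curved Mach stem, the curved reflected shock, the slip line and the jet boundary are all free. The range contains angles at which regular reflection is impossible, and on a part of it we obtain two different solutions with the same data. We also construct Mach reflections in a half-plane which approach the strong regular reflection at infinity. The flow angle and the pressure are found as a quasiconformal map onto a slit domain bounded by shock polars, and the length of the slit determines the position of the triple point.
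\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A supersonic stream that leaves a nozzle against a high receiver pressure is compressed by shocks. Courant and Friedrichs \cite{CF} asked for which receiver pressures such a flow exists, and where its shock fronts stand. For the Euler system, the known answers are explicit solutions and their small perturbations. In this paper we treat the question without a small parameter, for a flat nozzle and for a nozzle with a converging end. In the second case the shocks form a Mach reflection.

A steady plane flow of a polytropic gas satisfies
\begin{equation}\label{euler}
\Div(\rho\mathbf u)=0,\qquad \Div(\rho\mathbf u\otimes\mathbf u)+\nabla p=0,\qquad \Div(\rho B\mathbf u)=0.
\end{equation}
Here $\rho$ is the density, $\mathbf u$ the velocity, $q=|\mathbf u|$ the speed, $S$ the entropy, $p=e^S\rho^\gamma$ the pressure, with $\gamma>1$, and $B=\frac12q^2+\frac{\gamma p}{(\gamma-1)\rho}$. The Mach number is $M=q/c$, where $c^2=\gamma p/\rho$. We put $z=x+iy$, identify vectors with complex numbers, and measure the flow angle $\theta$ \emph{clockwise}:
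\[
\mathbf u=qe^{-i\theta}.
\]
The state of the gas is denoted by $U=(\theta,p,q,S)$. On a curve of discontinuity with normal $\boldsymbol\nu$, the Rankine--Hugoniot (R-H) conditions read
\begin{equation}\label{RH}
[\rho\,\mathbf u\cdot\boldsymbol\nu]=0,\qquad [\rho(\mathbf u\cdot\boldsymbol\nu)\mathbf u+p\boldsymbol\nu]=0,\qquad[\rho B\,\mathbf u\cdot\boldsymbol\nu]=0.
\end{equation}
The curve is a \emph{shock} if the gas crosses it and the pressure of the gas increases. It is a \emph{slip line} if the gas does not cross it. A \emph{piecewise smooth solution} is a $C^1$ solution of \eqref{euler} outside finitely many $C^1$ shocks and slip lines, continuous up to the boundary of each of the regions they cut out.

The nozzle is symmetric about the $x$-axis. Its upper wall is the half-line $\{x\le0,\ y=1\}$ followed by a straight \emph{flap} of length $\ell$, turned inwards by an angle $\alpha$. The flap runs from the corner $A=i$ to the \emph{lip} $i+\ell e^{-i\alpha}$. The flat nozzle is the case $\alpha=\ell=0$. The receiver is filled with gas at rest.

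\medskip
\noindent\textbf{The free boundary problem \SP.}
Let a uniform horizontal supersonic state $U_0$ and a receiver pressure $p_r$ be given. Find two $C^1$ curves from the lips to infinity, called the free streamlines, and a piecewise smooth solution in the region bounded by these curves and the walls, such that:
\begin{enumerate}
\item $U=U_0$ far upstream;
\item the velocity is tangent to the walls and to the free streamlines;
\item $p=p_r$ on the free streamlines.
\end{enumerate}
\medskip

We choose the unit of mass so that $\rho_0q_0=1$.

\subsection{Plane shocks and shock polars}

We recall the description of plane shocks from \cite[Chapter IV]{CF}. Let $U_j$ be a uniform supersonic state, and put
\[
\mu=\frac{\gamma-1}{\gamma+1},\qquad P_j=p_j\big((1+\mu)M_j^2-\mu\big).
\]
The states behind a shock with front state $U_j$ correspond one to one to the points of the \emph{shock polar}
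\begin{equation}\label{polar}
\begin{gathered}
\Gamma_j=\{(\theta,p):\ \theta=\theta_j\pm\delta_j(p),\ p_j<p\le P_j\},\\
\tan\delta_j(p)=\frac{p-p_j}{\rho_jq_j^2-(p-p_j)}\sqrt{\frac{P_j-p}{p+\mu p_j}},\qquad 0\le\delta_j<\frac\pi2 .
\end{gathered}
\end{equation}
This is a smooth simple arc. The function $B$ does not jump. The density behind the shock, and the angle $\beta_j(p)\in(0,\frac\pi2]$ between the shock and the incoming velocity, are given by
\begin{equation}\label{hug}
\frac{\rho}{\rho_j}=\frac{p+\mu p_j}{p_j+\mu p},\qquad M_j^2\sin^2\beta_j(p)=\frac{p+\mu p_j}{(1+\mu)p_j}.
\end{equation}
We write $\sigma_j(p)$ for the entropy behind the shock. The normal component of the velocity is supersonic ahead of the shock and subsonic behind it.

There are two distinguished pressures $p_j<p_j^s<p_j^d<P_j$. The state behind the shock is subsonic if and only if $p$ exceeds the \emph{sonic pressure} $p_j^s$. The deflection $\delta_j$ increases strictly up to the \emph{detachment pressure} $p_j^d$ and then decreases strictly. Hence the \emph{strong arc} $\Gamma_j\cap\{p\ge p_j^d\}$ is a graph
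\[
p=\Pi_j(\theta),\qquad|\theta-\theta_j|\le\delta_j(p_j^d),
\]
and $\Pi_j$ is a strictly decreasing function of $|\theta-\theta_j|$.

The top $N=(0,P_0)$ of $\Gamma_0$ represents the normal shock. We denote by $P^*>P_0$ the stagnation pressure behind it. If the nozzle is flat and $p_r=P_0$, a normal shock at any position $x=x_s\le0$ solves \SP.

For the nozzle with flaps we always assume that
\[
\alpha=\delta_0(p_1)\quad\text{for some }p_1\in(p_0,p_0^s).
\]
The corner $A$ then emits a straight \emph{incident shock} at the angle $\beta=\beta_0(p_1)$. Behind it is a uniform supersonic state $U_1$ with pressure $p_1$ and $\theta_1=\alpha$. A regular reflection of this shock at the axis exists if and only if $\Gamma_1$ meets the line $\theta=0$, that is, if and only if $\delta_1(p_1^d)\ge\alpha$.

\subsection{The problem with large data}

Consider first the flat nozzle. A solution of \SP\ is a \emph{transonic shock solution} if the following conditions hold. No symmetry is required.
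\begin{enumerate}
\item[(T1)] There is one shock $x=\varphi(y)$, with $\varphi\in C^1[-1,1]$ and $\varphi(\pm1)\le0$, and $U=U_0$ ahead of it.
\item[(T2)] The region $\mathcal D_+$ behind the shock is a Jordan domain in the Riemann sphere, and $U\in C^1(\mathcal D_+)$.
\item[(T3)] In $\mathcal D_+$ one has $0<\inf M\le\sup M<1$, and $(\theta,p)$ has a limit at infinity.
\end{enumerate}

\begin{thm}\label{thm:flat}
Let the nozzle be flat, and let $\gamma>1$ and $M_0>1$ be arbitrary. The problem \SP\ has a transonic shock solution if and only if
\[
p_0^s<p_r\le P_0 .
\]
If $p_r=P_0$, the only such solutions are the normal shocks. If $p_0^s<p_r<P_0$, then for every such solution $\varphi(\pm1)=0$, the function $\varphi$ is strictly concave, and $(\theta,p)$ maps $\mathcal D_+$ homeomorphically onto
\[
\{(\theta,p):\ p_r<p<P_0,\ |\theta|<\delta_0(p)\}.
\]
At least one of these solutions is symmetric and is $C^\infty$ in $\mathcal D_+$ and up to the open shock.
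\end{thm}

A piecewise smooth solution in a region above the line $y=0$, with velocity tangent to this line, will be called a \emph{Mach reflection of height $h$} if its discontinuities are four curves issuing from a \emph{triple point} at height $y=h>0$:
\begin{itemize}
\item the straight incident shock, which separates $U_0$ from $U_1$;
\item the Mach stem, a shock with front state $U_0$ which ends on $y=0$ at a right angle;
\item the reflected shock, with front state $U_1$;
\item an unbounded slip line, across which the entropy has a nonzero jump.
\end{itemize}
Behind the stem and the reflected shock we require that $0<\inf M\le\sup M<1$. We also require that the flow be $C^\infty$ in each of the two subsonic regions, and up to the two shocks except at their end points.

For the nozzle with flaps we make two assumptions, both of which can be read off from \eqref{polar}.
\begin{enumerate}
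\item[(H1)] $\max\{p_0^d,p_1^d\}\le p_r<\min\{P_0,P_1\}$ and $P_1<P^*$.
\item[(H2)] In the quadrant $\{\theta\ge0,\ p\ge p_r\}$ the polars $\Gamma_0$ and $\Gamma_1$ have exactly one common point $T=(\theta_T,p_T)$, and $0<\theta_T<\alpha$, $p_T>p_r$.
\end{enumerate}
The point $T$ is the classical three-shock configuration. Put $\beta_r=\beta_1(p_r)$ and
\begin{equation}\label{ellstar}
\begin{gathered}
\ell_0=\frac{\sin(\beta_r-\beta+\alpha)}{\sin\beta\,\sin\beta_r},\qquad
J=\int_{p_r}^{p_T}\frac{\dif p}{\max\{\alpha-\delta_1(p),0\}}\in(0,\infty],\\
\ell_*=\ell_0\exp\Big(-\frac{\pi K}{2J}\Big)>0 .
\end{gathered}
\end{equation}
Here $K$ is the ellipticity constant defined in \eqref{K}. It depends only on $\gamma$, $U_0$, $\alpha$ and $p_r$. The following theorem is the main result of the paper.

\begin{thm}\label{thm:mach}
Assume {\rm(H1)} and {\rm(H2)}, and let $0<\ell<\ell_*$.
\begin{enumerate}
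\item[(i)] The problem \SP\ has a symmetric solution whose upper half is a Mach reflection of some height $h\in(0,1)$. Its incident shock starts at $A$, and its reflected shock ends at the lip.
\item[(ii)] If moreover $\delta_0(p_r)<\alpha$, there is a second solution of this kind, whose reflected shock ends at an interior point of the flap and is perpendicular to the flap there.
\end{enumerate}
In both solutions the stem and the reflected shock are curved, and the free streamlines are strictly convex arcs. In the subsonic region $p_r\le p\le\max\{P_0,P_1\}$, and $(\theta,p)\to(0,p_r)$ at infinity.
\end{thm}

The method also applies when the incident shock comes from infinity and there is no receiver.

\begin{thm}\label{thm:plane}
Assume that $\delta_1(p_1^d)\ge\alpha$, and let $p_R=\Pi_1(0)$ be the pressure behind the strong regular reflection. Assume that $p_R<P^*$ and that the strong arcs of $\Gamma_0$ and $\Gamma_1$ meet at a point $(\theta_T,p_T)$ with $\theta_T(P_0-p_R)>0$. Then for every $h>0$ there is a Mach reflection of height $h$ in the whole half-plane $y>0$. Its stem and its reflected shock are strictly convex arcs, and $(\theta,p)\to(0,p_R)$ at infinity in the subsonic region.
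\end{thm}

\begin{rem}
For every $\gamma>1$ and every $M_0>\sqrt{(\gamma+3)/2}$, all the assumptions of Theorem \ref{thm:mach}(ii) hold on a nonempty open set of pairs $(\alpha,p_r)$. The assumptions of Theorem \ref{thm:plane} also hold on a nonempty open set of data. See Lemma \ref{lem:data}.

As a numerical illustration, take $\gamma=1.4$, $M_0=2$ and $p_1=2.25\,p_0$. Then $\alpha\approx15.5^\circ$ and $\delta_1(p_1^d)\approx10.1^\circ$, so regular reflection is impossible. In units of $p_0$,
\[
p_0^d\approx3.65,\quad p_1^d\approx4.167,\quad p_T\approx4.481,\quad P_0=4.5,\quad P_1\approx4.95,\quad P^*\approx5.64 .
\]
Part (i) applies for $4.17\le p_r\le4.48$, and part (ii) for $4.35\le p_r\le4.48$.
\end{rem}

\begin{rem}
Some bound on $\ell$ is necessary. Indeed, $\rho q$ nowhere exceeds its sonic value for the incoming gas, so the stream cannot pass through too narrow an opening. If $\delta_1(p_r)\ge\alpha$, then $J=\infty$ and $\ell_*=\ell_0$.

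We do not claim that $\ell_*$ is optimal, or that the solution of a given type is unique or dynamically stable. Exterior forces, and Mach reflections with supersonic flow behind the reflected shock, are not treated.
\end{rem}

The main difficulty with large data is that the curved shocks generate vorticity of order one. The coefficients of the elliptic part of \eqref{euler} then depend, along whole streamlines, on the unknown shape of the shocks. One must keep the flow away from both sonic and stagnation points while up to four free boundaries move.

We deal with this by prescribing the \emph{range} of $(\theta,p)$. The states ahead of the shocks are constant, so each shock is mapped into a known polar. The walls and the free streamline are mapped into known straight lines, and the slip line disappears because $\theta$ and $p$ are continuous across it. We therefore seek $(\theta,p)$ as a homeomorphism from a fixed domain in Lagrangian coordinates onto a domain bounded by these curves. Ellipticity is then an algebraic property of the target. The equations say that the map is conformal for two conformal structures, one on each side. Freezing both gives a uniquely solvable mapping problem, and the compactness of quasiconformal maps replaces a priori estimates.

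A second difficulty is the position of the triple point. A conformal map is fixed by three boundary points, and no parameter remains with which to match the length of the flap. We gain one by cutting the target along either polar, starting from $T$. Estimates of extremal length show that, as the cut varies, the length of the flap passes through every value in $(0,\ell_*)$.

The rigorous theory of multidimensional transonic shocks in nozzles has developed around two families of explicit solutions. The first is the radial shock in an expanding sector \cite{CF}, whose stability under perturbation of the walls and of the exit pressure was proved by Li, Xin and Yin \cite{LXY}. The second is the normal shock in a flat duct, whose study was begun by Chen and Feldman \cite{ChF1}. Its position is arbitrary, and Fang and Xin \cite{FX} showed how a small perturbation of the wall selects it. Fang and Gao \cite{FG}, whose paper is the starting point of this one, showed that a weak vertical gravity can do the same. Large gravity, rotation and three-dimensional forces were treated in \cite{FGXZ}, \cite{Z} and \cite{WY}, again for data close to those of a special shock solution.

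Uniqueness results without a closeness assumption on the solution are due to Fang, Liu and Yuan \cite{FLY} and, for slightly expanding nozzles, to Fang, Gao and Xiang \cite{FGX}. In particular, it is shown in \cite{FLY} that a constant pressure on the exit section of a flat duct must equal $P_0$. In \SP\ the receiver pressure is imposed where the stream touches the gas in the receiver, and the shock may leave the nozzle. Theorem \ref{thm:flat} shows that it does so on the whole interval $p_0^s<p_r<P_0$.

For shock reflection, global solutions with large data are known for regular reflection and for attached shocks in self-similar potential flow \cite{ChF2,EL}. A Mach reflection contains a slip line and requires the Euler system. S.~Chen proved the stability of steady and self-similar Mach configurations near the triple point \cite{C1,C2,C3}, and studied globally the stationary Mach reflection, whose slip line is nearly parallel to the wall \cite{C4}. A recent local stability theorem is due to J.~Chen, Deng and You \cite{CDY}. These works perturb configurations of straight lines and constant states. To our knowledge, Theorems \ref{thm:mach} and \ref{thm:plane} give the first global Mach reflections with curved fronts that are not obtained in this way.

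Several of our tools are classical. The Lagrange transformation was applied to Mach configurations in \cite{C1}. Hodograph diagrams bounded by shock polars go back to Guderley \cite{Gu}. The elliptic system for $(\theta,p)$ and its mapping properties have been used to derive properties of given rotational flows; see \cite{Sh,Se,FLY}. The solution of nonlinear elliptic systems by quasiconformal maps and a fixed point theorem goes back to Lavrentiev, Bers, Nirenberg and Bojarski; see \cite{Be,AIM}. What is added here is an existence proof in which the entropy is generated by the unknown shocks, and the use of the slit to place the triple point.

\subsection{Outline of the paper}

Section 2 reduces the existence statements to one problem \HP\ in a fixed domain. Section 3 treats quasiconformal maps onto slit domains. Section 4 relates the slit to the position of the triple point. Section 5 solves \HP\ by a fixed point argument. Section 6 returns to the physical plane and completes the proofs.

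\section{The Lagrange transformation and the hodograph problem}

\subsection{Reformulation by the Lagrange transformation}

Let $\partial_{\mathbf t}$ and $\partial_{\mathbf n}$ be the derivatives in the directions $e^{-i\theta}$ and $ie^{-i\theta}$. For $C^1$ flows with $q>0$, the system \eqref{euler} is equivalent to $\partial_{\mathbf t}S=\partial_{\mathbf t}B=0$ and
\begin{equation}\label{natural}
\partial_{\mathbf n}\theta=-\frac{1-M^2}{\rho q^2}\,\partial_{\mathbf t}p,\qquad
\partial_{\mathbf n}p=\rho q^2\,\partial_{\mathbf t}\theta .
\end{equation}
For a subsonic flow put $k=\sqrt{1-M^2}$ and $\kappa=k/(\rho q^2)$. Then \eqref{natural} reads
\begin{equation}\label{CR}
\partial_{\mathbf n}\theta+i\kappa\,\partial_{\mathbf n}p=ik\,(\partial_{\mathbf t}\theta+i\kappa\,\partial_{\mathbf t}p).
\end{equation}
In the flows that we construct, $B$ has the value $B_0$ everywhere. Thus $\rho,q,M,k,\kappa$ are functions of $(p,S)$. Since $c^2=\gamma p^{1-1/\gamma}e^{S/\gamma}$ and $q^2=2B_0-2c^2/(\gamma-1)$,
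\begin{equation}\label{mono}
q^2\text{ and }M^2\text{ decrease strictly in }p\text{ and in }S .
\end{equation}

We use Cartesian coordinates aligned with the flap, $\xi+i\zeta=e^{i\alpha}z$, and put $\chi=\alpha-\theta$. Suppose that $|\chi|<\frac\pi2$. The stream function $\eta$, with $\eta=0$ on the axis, is characterized by
\begin{equation}\label{lag}
\dif\zeta=\tan\chi\,\dif\xi+\frac{\dif\eta}{\rho q\cos\chi}.
\end{equation}
In the coordinates $(\xi,\eta)$ one has $S=S(\eta)$ and
\begin{equation}\label{fields}
\partial_{\mathbf t}=\cos\chi\,\partial_\xi,\qquad\partial_{\mathbf n}=-\sin\chi\,\partial_\xi+\rho q\,\partial_\eta .
\end{equation}
Because $\partial_p(\rho q)^{-1}=(1-M^2)/(\rho^2q^3)$, the first equation in \eqref{natural} is equivalent to
\begin{equation}\label{mass}
\partial_\eta\tan\chi=\partial_\xi\Big(\frac1{\rho q\cos\chi}\Big).
\end{equation}

For $w=(\theta_j\pm\delta_j(p),p)\in\Gamma_j$ put
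\begin{equation}\label{Z}
Z_j(w)=\frac{e^{-i\theta_j}}{\rho_jq_j}\big(\mp\cot\beta_j(p)+i\big).
\end{equation}
This vector is tangent to the shock that produces the state $w$. The number $\mp\cot\beta_j(p)$ is a smooth coordinate on $\Gamma_j$, so $Z_j$ is smooth and turns strictly monotonically along $\Gamma_j$. The mass flux across $Z_j$ is one:
\begin{equation}\label{flux}
\rho q\Ima\big(e^{i\theta}Z_j(w)\big)=1\quad\text{on both sides of the shock.}
\end{equation}
Hence a shock parametrized by $\eta$ satisfies $z'(\eta)=Z_j$.

Let the transonic shocks be $\xi=f(\eta)$, so that $f'=\Rea(e^{i\alpha}Z_j)$, and put $X=\xi-f(\eta)$. By \eqref{fields}, in the coordinates $(X,\eta)$ the equation \eqref{CR} becomes
\begin{equation}\label{main}
\partial_\eta\theta+i\kappa\,\partial_\eta p=\Lambda\,(\partial_X\theta+i\kappa\,\partial_Xp).
\end{equation}
Consider a point where $(\theta,p)=w$, on a streamline that left a shock with the state $w'=(\theta',p')\in\Gamma_j$. The coefficients at this point are
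\begin{equation}\label{coef}
\Lambda=\Lambda_j(w,w'):=\Rea\big(e^{i\alpha}Z_j(w')\big)+\frac{\sin\chi+ik\cos\chi}{\rho q},\qquad
\kappa=\kappa_j(w,w'):=\frac k{\rho q^2},
\end{equation}
where $\rho,q,k$ are evaluated at $(p,\sigma_j(p'))$.

The incident shock is parametrized by $z_I(\eta)=(1-\eta)\cot\beta+i\eta$. Conservation of mass gives $\rho_1q_1\sin(\beta-\alpha)=\sin\beta$. It follows that, for $w\in\Gamma_1$,
\begin{equation}\label{b}
Z_1(w)-z_I'=b(w)e^{-i\alpha},\qquad b(w)=\frac{\cot(\beta-\alpha)\mp\cot\beta_1(p)}{\rho_1q_1}.
\end{equation}
Since $M_1\sin(\beta-\alpha)<1<M_1\sin\beta_1(p)$, the function $b$ is positive and bounded. In the setting of Theorem \ref{thm:mach}, the monotonicity of $\beta_1$ gives
\begin{equation}\label{blow}
b(w)\ge\frac{\cot(\beta-\alpha)-\cot\beta_r}{\rho_1q_1}=\ell_0>0\qquad\text{if }p\ge p_r .
\end{equation}

\subsection{The hodograph domains}

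We identify $(\theta,p)$ with $\theta+ip$, and $(X,\eta)$ with $X+i\eta$. In each of four cases we define a Jordan domain $D$ with marked boundary points $N,O,V$. In the first three cases $O=(0,p_r)$, and there is a further marked point $E$.

\smallskip
\emph{Case 1} (Theorem \ref{thm:flat}, with $p_0^s<p_r<P_0$). Here $\alpha=0$, only $j=0$ occurs, and
\[
D=\{p_r<p<P_0,\ 0<\theta<\delta_0(p)\},\qquad V=E=(\delta_0(p_r),p_r).
\]

\emph{Cases 2 and 3} (Theorem \ref{thm:mach}(i) and (ii)). In Case 2 let $V=E=(\alpha+\delta_1(p_r),p_r)$. In Case 3 let $V=(\alpha,P_1)$ and $E=(\alpha,p_r)$. With $\theta_V$ the abscissa of $V$, put
\[
D=\{0<\theta<\theta_V,\ p_r<p<\Pi(\theta)\},\qquad
\Pi=\begin{cases}\Pi_0&\text{on }[0,\theta_T],\\ \Pi_1&\text{on }[\theta_T,\theta_V].\end{cases}
\]

\emph{Case 4} (Theorem \ref{thm:plane}). Among the points allowed in the theorem, let $T$ be the one with the smallest $|\theta_T|$. Let $D$ be the region between the graphs of $\Pi_0$ and $\Pi_1$ over the interval with end points $0$ and $\theta_T$. Put $O=(0,p_R)$ and $V=T$.
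\smallskip

In every case the points $N,O,V$ follow one another counterclockwise on $\partial D$. In Case 4 this is the meaning of the assumption $\theta_T(P_0-p_R)>0$. Let
\[
Q=\{X>0,\ 0<\eta<m\},\qquad\widehat Q=\overline Q\cup\{\infty\},
\]
where $m=1$ in Cases 1--3 and $m=\infty$ in Case 4. The points $0,\infty,i$ follow one another counterclockwise on the boundary of $Q$.

In Cases 2 and 3 we also need slits. Put
\[
\lambda_-=\max\{0,\alpha-\delta_1(p_r)\},\qquad\lambda_+=\delta_0(p_r),
\]
so that $\lambda_-<\theta_T<\lambda_+$. For $0\le\theta\le\alpha$, the function $\Pi_0$ decreases and $\Pi_1$ increases. Thus $\Pi_1<\Pi_0$ on $[\lambda_-,\theta_T)$, and $\Pi_0<\Pi_1$ immediately to the right of $\theta_T$. By (H2), the last inequality persists as long as both graphs stay in $\{p\ge p_r\}$. Therefore $\lambda_+<\alpha+\delta_1(p_r)$, and $\Pi_0<\Pi_1$ on $(\theta_T,\lambda_+]$. In Case 3 we have assumed $\lambda_+<\alpha$, so $\lambda_+<\theta_V$ in both cases.

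For $\lambda\in(\lambda_-,\lambda_+)$ define
\[
\Sigma_\lambda=\begin{cases}\{(\theta,\Pi_1(\theta)):\lambda\le\theta\le\theta_T\}&\text{if }\lambda\le\theta_T,\\
\{(\theta,\Pi_0(\theta)):\theta_T\le\theta\le\lambda\}&\text{if }\lambda\ge\theta_T,\end{cases}
\qquad D_\lambda=D\setminus\Sigma_\lambda .
\]
The slit $\Sigma_\lambda$ lies in $D$ except for its end point $T$, so $D_\lambda$ is simply connected. In Cases 1 and 4 there is no parameter $\lambda$, and $D_\lambda$ means $D$.

\begin{lem}\label{lem:ell}
The functions $\sigma_j$ are strictly increasing, and $\sigma_1(p)<\sigma_0(p)$ whenever both are defined. For all $w=(\theta,p)\in\overline D$ and $w'=(\theta',p')\in\Gamma_j\cap\overline D$,
\[
|\alpha-\theta|<\frac\pi2,\qquad 0<M^2\big(p,\sigma_j(p')\big)<1 .
\]
\end{lem}

\begin{proof}
By \eqref{hug}, a shock with pressure ratio $e^t$ raises the entropy by
\[
s(t)=t-\gamma\ln\frac{e^t+\mu}{1+\mu e^t},\qquad\text{and}\qquad s'(t)=1-\frac{\gamma(1-\mu^2)}{1+\mu^2+2\mu\cosh t}.
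\]
So $s(0)=s'(0)=0$ and $s$ is strictly convex for $t\ge0$. Hence $s$ increases, and $s(t_1)+s(t_2)<s(t_1+t_2)$ for $t_1,t_2>0$. This proves the first assertion, which is the polytropic case of the triple-shock entropy theorem \cite{HM}.

The bound on $\alpha-\theta$ holds because every deflection, $\alpha$ included, is smaller than $\frac\pi2$.

Let $[p_-,p_+]$ be the range of $p$ on $\overline D$. Let $n=0$ in Case 1 and $n=1$ otherwise. Then $p_n^s<p_-\le P_n$ and $\sigma_j(p')\ge\sigma_n(p_-)$. By \eqref{mono},
\[
M^2(p,\sigma_j(p'))\le M^2(p_-,\sigma_n(p_-))<1 .
\]

For the lower bound, note that $p_+<P^*$ in all cases. So $q^2(p,S)>0$ whenever $S\le\sigma_0(P_0)$. This covers $j=0$. It also covers $j=1$ if $p_+\le P_0$, for then $\sigma_1(p')<\sigma_0(p')\le\sigma_0(P_0)$. If $j=1$ and $p_+>P_0$, then $p_+\le P_1$, and $q^2(p,\sigma_1(p'))\ge q^2(P_1,\sigma_1(P_1))>0$.
\end{proof}

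Thus the functions \eqref{coef} are smooth on the compact sets $\overline D\times(\Gamma_j\cap\overline D)$, with $\Ima\Lambda_j>0$ and $\kappa_j>0$. Let $\mathcal L$ be the convex hull of all the values of the $\Lambda_j$, and $\mathcal K$ that of the values of the $\kappa_j$. These are compact subsets of the upper half-plane and of $(0,\infty)$. Define
\begin{equation}\label{K}
K=\max_{\Lambda\in\mathcal L}\frac{|\Lambda+i|+|\Lambda-i|}{|\Lambda+i|-|\Lambda-i|}\cdot\max_{\kappa\in\mathcal K}\max\{\kappa,\kappa^{-1}\}.
\end{equation}
This constant does not depend on $\lambda$ or on $\ell$.

\subsection{The reformulated problem and its solvability}\

\medskip
\noindent\textbf{The hodograph problem \HP.}
Find a continuous map $W=(\theta,p):\widehat Q\to\overline D$ with $\nabla W\in L^2(Q)$ and
\begin{equation}\label{norm}
W(0)=N,\qquad W(\infty)=O,\qquad W(i)=V,
\end{equation}
together with numbers $h$ and $X_E$, such that the following conditions hold.
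\begin{enumerate}
\item[(B1)] $\theta=0$ on $\{\eta=0\}$.
\item[(B2)] $W(i\eta)\in\Gamma_0$ for $0<\eta<h$, and $W(i\eta)\in\Gamma_1$ for $h<\eta<m$. Here $h=1$ in Cases 1 and 4, and $0<h<1$ in Cases 2 and 3.
\item[(B3)] In Cases 1--3, on $\{\eta=1\}$ one has $\theta=\alpha$ for $0<X<X_E$ and $p=p_r$ for $X\ge X_E$. Here $X_E=0$ in Cases 1 and 2, and $X_E>0$ in Case 3.
\item[(B4)] Let $j(\eta)=0$ for $\eta<h$ and $j(\eta)=1$ for $\eta>h$. The equation \eqref{main} holds almost everywhere in $Q$ with
\[
\Lambda=\Lambda_{j(\eta)}\big(W(X+i\eta),W(i\eta)\big),\qquad\kappa=\kappa_{j(\eta)}\big(W(X+i\eta),W(i\eta)\big).
\]
\item[(B5)] In Cases 2 and 3,
\begin{equation}\label{L}
L(W):=\int_h^1b(W(i\eta))\,\dif\eta+X_E=\ell .
\end{equation}
\end{enumerate}
\medskip

By \eqref{b}, the integral in \eqref{L} is the distance from the corner $A$ to the end of the reflected shock. The number $X_E$ is the distance from there to the lip.

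\begin{thm}\label{thm:HP}
In each of the four cases, with $0<\ell<\ell_*$ in Cases 2 and 3, the problem \HP\ has a solution which is a $K$-quasiconformal homeomorphism of $Q$ onto one of the domains $D_\lambda$.
\end{thm}

\section{A preliminary: quasiconformal maps onto slit domains}

Let $\mathbb D$ be the unit disc. We use the following standard facts. For (Q1)--(Q3) see \cite{LV,AIM}, and for (Q4) see \cite[Sections 1.4, 2.2 and 2.3]{Po}.
\begin{enumerate}
\item[(Q1)] If $\nu$ is measurable and $|\nu|\le\nu_0<1$, there is a unique quasiconformal homeomorphism $F$ of the sphere that fixes $0,1,\infty$ and satisfies $F_{\bar z}=\nu F_z$. If $\nu_n\to\nu$ almost everywhere, with the same bound, the corresponding maps and their inverses converge uniformly in the spherical metric. Quasiconformal maps preserve null sets. Almost everywhere, they have positive Jacobian and obey the chain rule.
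\item[(Q2)] A $K$-quasiconformal self-map of $\mathbb D$ extends to a homeomorphism of $\overline{\mathbb D}$. Suppose that, for a sequence of such maps, the images of three fixed boundary points converge to three distinct points. Then a subsequence converges uniformly to a $K$-quasiconformal self-map.
\item[(Q3)] The modulus of a family of curves is the infimum of $\iint\varrho^2$ over all Borel functions $\varrho\ge0$ with $\int\varrho\,\dif s\ge1$ on each locally rectifiable curve of the family. A $K$-quasiconformal map changes moduli by a factor between $K^{-1}$ and $K$.
\item[(Q4)] A conformal map of $\mathbb D$ onto a bounded domain with locally connected boundary extends continuously to $\overline{\mathbb D}$. For a Jordan domain with a slit, the boundary values run once around the boundary in the positive direction, passing along both edges of the slit. No point has more than two preimages, and the points off the slit have exactly one. Suppose that uniformly bounded simply connected domains contain a fixed disc, converge in the sense of Carath\'eodory, and have uniformly locally connected complements. Then their Riemann maps, normalized at the centre of that disc, converge uniformly on $\overline{\mathbb D}$.
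\end{enumerate}

Let $\phi_\lambda:\mathbb D\to D_\lambda$ be the Riemann map, normalized at a point of $D$ that lies on neither polar. Fix a conformal map $\psi:Q\to\mathbb D$. It extends to a homeomorphism of $\widehat Q$ onto $\overline{\mathbb D}$. Every $K$-quasiconformal homeomorphism $W:Q\to D_\lambda$ has the form
\begin{equation}\label{fact}
W=\phi_\lambda\circ H\circ\psi
\end{equation}
with a $K$-quasiconformal self-map $H$ of $\mathbb D$. So $W$ extends continuously to $\widehat Q$. Also $\nabla W\in L^2(Q)$, because the integral of the Jacobian is the area of $D$. Let $\mF_\lambda$ be the set of those $W$ which satisfy \eqref{norm}.

\begin{lem}\label{lem:bdry}
Each $W\in\mF_\lambda$ satisfies {\rm(B1)--(B3)}, with uniquely determined numbers $h=h(W)$ and, in Cases 1--3, $X_E=X_E(W)$.
\end{lem}

\begin{proof}
By (Q2) and (Q4), $W$ maps $\{\eta=0\}$ onto the segment $NO$. In Cases 1--3 it maps $\{\eta=1\}$ homeomorphically onto the broken line $VEO$, and $X_E$ is determined by $W(X_E+i)=E$. This gives (B1) and (B3). In Cases 1 and 4, (B2) follows in the same way.

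In Cases 2 and 3, as $\eta$ increases from $0$ to $1$, the point $W(i\eta)$ moves along $\Gamma_0$ from $N$ to $T$. It then moves along the slit to its tip and back to $T$, and finally along $\Gamma_1$ to $V$. So (B2) holds if $h$ is the last visit to $T$ when $\lambda\ge\theta_T$, and the first visit when $\lambda\le\theta_T$. If two numbers $h<h'$ both satisfied (B2), then $W=T$ on $[ih,ih']$ by (H2). This contradicts (Q4).
\end{proof}

\begin{lem}\label{lem:comp}
Let $\lambda_n\to\lambda\in(\lambda_-,\lambda_+)$ and $W_n\in\mF_{\lambda_n}$. Then a subsequence converges uniformly on $\widehat Q$ to some $W\in\mF_\lambda$. Along it, $W_n^{-1}(w)\to W^{-1}(w)$ for each $w\in D_\lambda$, and $h$, $X_E$ and $L$ converge to their values at $W$. The same holds in Cases 1 and 4, without the parameter.
\end{lem}

\begin{proof}
The domains $D_{\lambda_n}$ converge to $D_\lambda$ in the sense of Carath\'eodory. All their slits are subarcs, starting at $T$, of two fixed compact arcs that meet $\mathbb C\setminus D$ only at $T$. Consider two nearby points of $\mathbb C\setminus D_{\lambda_n}$. Either both lie on the slit, or both lie in $\mathbb C\setminus D$, or both are close to $T$. In each case they are joined by a small connected subset of $\mathbb C\setminus D_{\lambda_n}$, uniformly in $n$. By (Q4), $\phi_{\lambda_n}\to\phi_\lambda$ uniformly on $\overline{\mathbb D}$.

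Each of the points $N,O,V$ has a single preimage under $\phi_\lambda$. Hence their preimages under $\phi_{\lambda_n}$ converge to three distinct points. Applying (Q2) to the maps $H_n$ in \eqref{fact}, we obtain the subsequence and its limit $W\in\mF_\lambda$.

A point $w\in D_\lambda$ lies in $D_{\lambda_n}$ for large $n$ and has a single preimage under $W$ in the compact set $\widehat Q$. So $W_n^{-1}(w)\to W^{-1}(w)$. The same argument applies to $E$ and gives the convergence of $X_E$. Every limit point of $h(W_n)$ satisfies the inclusions in (B2) for $W$, and so equals $h(W)$ by the last step of the preceding proof. The convergence of $L$ now follows from \eqref{L}.
\end{proof}

We next solve the problem with frozen coefficients. Let $\mathcal C$ be the set of pairs of measurable functions
\[
\Lambda:Q\to\mathcal L,\qquad\kappa:D\to\mathcal K .
\]
It is a nonempty closed convex subset of $L^1(Q;e^{-X-\eta}\dif X\dif\eta)\times L^1(D)$. Note that $\kappa$ is frozen as a function on the \emph{target}.

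\begin{lem}\label{lem:frozen}
To each $(\Lambda,\kappa)\in\mathcal C$ and each $\lambda$ one can assign a map $W[\Lambda,\kappa,\lambda]=(\theta,p)\in\mF_\lambda$ such that
\begin{equation}\label{frozen}
\partial_\eta\theta+i\kappa(W)\,\partial_\eta p=\Lambda\,\big(\partial_X\theta+i\kappa(W)\,\partial_Xp\big)\quad\text{a.e. in }Q,
\end{equation}
and such that $W[\Lambda,\kappa,\lambda]$ depends continuously on $(\Lambda,\kappa,\lambda)$ in the uniform norm.
\end{lem}

\begin{proof}
Extend $\Lambda$ by $i$ and $\kappa$ by $1$ to the whole plane. Let $F(X+i\eta)$ and $G(\theta+ip)$ be the maps of (Q1) with the Beltrami coefficients $\frac{1+i\Lambda}{1-i\Lambda}$ and $\frac{1-\kappa}{1+\kappa}$. This means that
\[
\dif F=\partial_XF\,(\dif X+\Lambda\,\dif\eta),\qquad\dif G=\partial_\theta G\,(\dif\theta+i\kappa\,\dif p).
\]
If $\phi$ is a conformal map of the Jordan domain $F(Q)$ onto $G(D_\lambda)$, then $W=G^{-1}\circ\phi\circ F$ is $K$-quasiconformal by \eqref{K}. The triples $0,\infty,i$ and $N,O,V$ have the same orientation. A conformal automorphism of $F(Q)$ can be prescribed at three boundary points, and is determined by these values. So exactly one $\phi$ gives \eqref{norm}. We define $W[\Lambda,\kappa,\lambda]$ by this choice. It is the unique $W\in\mF_\lambda$ for which $G\circ W\circ F^{-1}$ is holomorphic.

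Differentiating $G\circ W=\phi\circ F$ shows that, almost everywhere, $\dif\theta+i\kappa(W)\dif p$ is a complex multiple of $\dif X+\Lambda\,\dif\eta$. This is \eqref{frozen}.

Let $(\Lambda_n,\kappa_n,\lambda_n)\to(\Lambda,\kappa,\lambda)$. Every subsequence has a further subsequence along which the coefficients converge almost everywhere and, by Lemma \ref{lem:comp}, the maps $W_n$ converge uniformly to some $W\in\mF_\lambda$. By (Q1), the holomorphic functions $G_n\circ W_n\circ F_n^{-1}$ converge locally uniformly in $F(Q)$ to $G\circ W\circ F^{-1}$. This function is therefore holomorphic, and $W=W[\Lambda,\kappa,\lambda]$. Continuity follows.
\end{proof}

\section{The position of the triple point}

This section concerns Cases 2 and 3. A long slit along $\Gamma_1$ keeps the triple point away from the corner $A$, and a long slit along $\Gamma_0$ pushes it into the corner. Both estimates hold for all maps in $\mF_\lambda$, whether or not they solve an equation.

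We use three elementary moduli. Concentric quarter circles with radii in $(r_1,r_2)$ have modulus $\frac2\pi\ln\frac{r_2}{r_1}$. Vertical segments of length one over an interval of length $a$ have modulus $a$. Curves that cross an annulus with radii $r_1<r_2$ have modulus at most $2\pi/\ln\frac{r_2}{r_1}$.

\begin{lem}\label{lem:long}
Let $\lambda_-<\lambda<\theta_T$ and $W\in\mF_\lambda$. Then
\[
L(W)\ge\ell_0(1-h)\ge\ell_0\exp\Big(-\frac{\pi K}{2J_\lambda}\Big),\qquad
J_\lambda=\int_{\Pi_1(\lambda)}^{p_T}\frac{\dif p}{\alpha-\delta_1(p)}.
\]
Moreover, $J_\lambda\to J$ as $\lambda\to\lambda_-$.
\end{lem}

\begin{proof}
The first inequality follows from \eqref{L} and \eqref{blow}. Consider the quarter circles in $Q$ with centre $i$ and radii in $(1-h,1)$. The image of each starts on the open arc $NT$ of $\Gamma_0$ and ends on the broken line $VEO$. It cannot cross the slit. So it must pass from the top to the bottom of the channel
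\[
R=\{\Pi_1(\lambda)<p<p_T,\ 0<\theta<\alpha-\delta_1(p)\},
\]
which lies between the line $\theta=0$ and the slit.

Let $\varrho=\big(J_\lambda(\alpha-\delta_1(p))\big)^{-1}$ in $R$ and $\varrho=0$ elsewhere. Then $\int\varrho\,\dif s\ge1$ on every image curve, and $\iint\varrho^2=1/J_\lambda$. By (Q3),
\[
\frac2\pi\ln\frac1{1-h}\le\frac K{J_\lambda},
\]
which is the second inequality.

If $\delta_1(p_r)<\alpha$, then $\Pi_1(\lambda_-)=p_r$, so $J_\lambda\to J<\infty$. Otherwise $\lambda_-=0$, and the smooth function $\alpha-\delta_1$ vanishes at $\Pi_1(0)\in[p_r,p_T)$. Then $J_\lambda\to\infty=J$.
\end{proof}

\begin{lem}\label{lem:short}
As $\lambda\to\lambda_+$, one has $\sup_{W\in\mF_\lambda}L(W)\to0$.
\end{lem}

\begin{proof}
Put $\varepsilon=\Pi_0(\lambda)-p_r$, which tends to zero. Assume that $\lambda>\theta_T$ and $\varepsilon<\lambda$, and let
\[
R'=\{0<\theta<\lambda,\ p_r<p<\Pi_0(\theta)\}\subset D_\lambda .
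\]
The only part of $\partial R'$ inside $D_\lambda$ is the vertical segment of length $\varepsilon$ below the tip of the slit.

Consider two families of curves in $Q$: the quarter circles with centre $0$ and radii in $(h,1)$, and the vertical segments over $(0,X_E)$. Each image curve starts on the open segment $NO$. It ends either on $\Gamma_1\cap\{\theta>\theta_T\}$ or on the segment $VE$, hence outside $\overline{R'}$. It therefore meets the vertical segment below the tip. So it crosses the annulus with centre $(\lambda,p_r)$ and radii $\varepsilon$ and $\lambda$. By (Q3),
\[
\max\Big\{\frac2\pi\ln\frac1h,\ X_E\Big\}\le\frac{2\pi K}{\ln(\lambda/\varepsilon)}\longrightarrow0 .
\]
Since $b$ is bounded, the assertion follows from \eqref{L}.
\end{proof}

\section{The nonlinear iteration scheme}

For $W\in\mF_\lambda$, let $j(\eta)$ be as in (B4), with $h=h(W)$. We define the updated coefficients by
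\begin{equation}\label{update}
\begin{aligned}
\Lambda_W(X+i\eta)&=\Lambda_{j(\eta)}\big(W(X+i\eta),W(i\eta)\big),\\
\kappa_W(w)&=\kappa_{j(\eta)}\big(w,W(i\eta)\big),\quad\text{where }\eta=\Ima W^{-1}(w).
\end{aligned}
\end{equation}
The line $\{\eta=h\}$, its image under $W$, and the slit are null sets. So these functions are defined almost everywhere in $Q$ and in $D$. By the choice of $\mathcal L$ and $\mathcal K$, we have $(\Lambda_W,\kappa_W)\in\mathcal C$.

\begin{lem}\label{lem:update}
If $W_n\to W$ as in Lemma \ref{lem:comp}, then $(\Lambda_{W_n},\kappa_{W_n})\to(\Lambda_W,\kappa_W)$ in $\mathcal C$.
\end{lem}

\begin{proof}
We have $h(W_n)\to h(W)$, the maps $W_n$ converge uniformly, and their inverses converge pointwise in $D_\lambda$. Hence $\Lambda_{W_n}\to\Lambda_W$ at every point of $Q$ with $\eta\ne h(W)$, and $\kappa_{W_n}\to\kappa_W$ at the image of every such point. All these functions are uniformly bounded, so dominated convergence applies.
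\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HP}]
Consider Cases 2 and 3. Since $0<\ell<\ell_*$, Lemmas \ref{lem:long} and \ref{lem:short} give $\lambda_1<\theta_T<\lambda_2$ in $(\lambda_-,\lambda_+)$ such that
\begin{equation}\label{signs}
L>\ell\ \text{ on }\mF_{\lambda_1},\qquad L<\ell\ \text{ on }\mF_{\lambda_2}.
\end{equation}
Let $r:\mathbb R\to[\lambda_1,\lambda_2]$ be the nearest point projection. Define a self-map of $\mathcal C\times[\lambda_1,\lambda_2]$ by
\[
\mathcal T(\Lambda,\kappa,\lambda)=\big(\Lambda_W,\ \kappa_W,\ r(\lambda+L(W)-\ell)\big),\qquad W=W[\Lambda,\kappa,\lambda].
\]
It is continuous by Lemmas \ref{lem:frozen}, \ref{lem:comp} and \ref{lem:update}. Its range is relatively compact by Lemmas \ref{lem:comp} and \ref{lem:update}. By Schauder's theorem \cite[Corollary 11.2]{GT} it has a fixed point $(\Lambda,\kappa,\lambda)$. Let $W$ be the corresponding map.

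If $\lambda=\lambda_1$, then \eqref{signs} gives $r(\lambda+L(W)-\ell)>\lambda_1$, which is impossible at a fixed point. In the same way $\lambda\ne\lambda_2$. Thus $\lambda$ is an interior point, and $L(W)=\ell$. This is (B5). The conditions (B1)--(B3) hold by Lemma \ref{lem:bdry}. Since $\Lambda=\Lambda_W$ and $\kappa=\kappa_W$, the equation \eqref{frozen} is (B4).

In Cases 1 and 4 the same argument applies to the map $(\Lambda,\kappa)\mapsto(\Lambda_W,\kappa_W)$ on $\mathcal C$.
\end{proof}

\section{Regularity and the proofs of the main theorems}

\subsection{Regularity of the subsonic flow}

The coefficients of \eqref{main} contain the trace of $W$ on the shocks. Regularity must therefore be proved there first.

\begin{lem}\label{lem:reg}
A solution of \HP\ is $C^\infty$ on $\{X\ge0,\ 0<\eta<m,\ \eta\ne h\}$. In Case 1, its extension with $\theta$ odd and $p$ even in $\eta$ is $C^\infty$ on $\{X\ge0,\ |\eta|<1\}$.
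\end{lem}

\begin{proof}
Let $\eta_0\in(0,m)$ with $\eta_0\ne h$, and put $j=j(\eta_0)$. Choose smooth coordinates $(a_1,a_2)$ near $W(i\eta_0)$ in which $\Gamma_j=\{a_1=0\}$. We regard $a=(a_1,a_2)^\top$ as a function of $(X,\eta)$ in a small rectangle $[0,\epsilon)\times(\eta_0-\epsilon,\eta_0+\epsilon)$. Then $a\in H^1\cap C^0$, and $a_1=0$ on $X=0$.

The equation \eqref{main} takes the form $\partial_\eta a=\mathcal A\,\partial_Xa$. The real matrix $\mathcal A$ is a smooth function of $W(X+i\eta)$ and $W(i\eta)$, and its eigenvalues are $\Lambda$ and $\overline\Lambda$. These are not real, so $\mathcal A_{12}\ne0$, and
\begin{equation}\label{conj}
\partial_Xa_2=\frac{\partial_\eta a_1-\mathcal A_{11}\partial_Xa_1}{\mathcal A_{12}},\qquad
\partial_\eta a_2=\frac{\mathcal A_{22}\partial_\eta a_1-(\det\mathcal A)\,\partial_Xa_1}{\mathcal A_{12}} .
\end{equation}
Eliminating $a_2$ gives a homogeneous equation in divergence form for $a_1$. Its symbol at the covector $(\omega_1,\omega_2)$ is $|\omega_2-\Lambda\omega_1|^2/\mathcal A_{12}$. So it is uniformly elliptic, with continuous coefficients.

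By Meyers' theorem \cite{Me}, applied after odd reflection in $X=0$, we have $\nabla a_1\in L^s$ near $i\eta_0$ for some $s>2$. By \eqref{conj} the same holds for $a_2$. Thus $W\in C^{0,\tau}$ in a smaller rectangle, for some $\tau\in(0,1)$.

Suppose that $W\in C^{n,\tau}$ in such a rectangle. Then its trace on $X=0$, and hence $\mathcal A$, is of class $C^{n,\tau}$. Schauder theory for the Dirichlet problem \cite[Sections 8.11 and 6.4]{GT} gives $a_1\in C^{n+1,\tau}$ locally, and \eqref{conj} gives the same for $a_2$. By induction $W$ is smooth near $i\eta_0$.

So $W(i\eta)$ is smooth for $\eta\ne h$. The same argument, with $a=(\theta,p)^\top$ and interior estimates, now applies at the points with $X>0$ and $\eta\ne h$.

In Case 1 the extension is locally in $H^1$ by (B1), and it maps $\{X=0\}$ into $\Gamma_0$. Since $\alpha=0$, changing the signs of $\theta$ and $\theta'$ in \eqref{coef} replaces $\Lambda$ by $-\overline\Lambda$ and leaves $\kappa$ unchanged. Hence the extension satisfies the equation in (B4) for $|\eta|<1$, and the proof applies also with $\eta_0=0$.
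\end{proof}

\subsection{Return to the physical plane}

Let $W$ be given by Theorem \ref{thm:HP}. We construct the flow in three steps.

\smallskip
\textbf{Step 1}: \emph{the fronts and the states.} Define the transonic shocks by
\[
z_s(\eta)=z_I(h)+\int_h^\eta Z_{j(t)}\big(W(it)\big)\,\dif t,\qquad f(\eta)=\Rea\big(e^{i\alpha}z_s(\eta)\big).
\]
In Case 1, $z_I(h)$ means $A$. Since $\Ima Z_0=1$, we have $\Ima z_s(\eta)=\eta$ for $\eta\le h$. For $\eta>h$, \eqref{b} gives
\begin{equation}\label{gap}
z_s(\eta)=z_I(\eta)+d(\eta)e^{-i\alpha},\qquad d(\eta)=\int_h^\eta b(W(it))\,\dif t>0 .
\end{equation}

We define a state $U$ on the whole strip $\mathbb R\times(0,m)$ of the $(X,\eta)$-plane. For $X>0$ let
\[
(\theta,p)=W,\qquad S=\sigma_{j(\eta)}\big(p(0,\eta)\big),\qquad B=B_0 .
\]
By Lemma \ref{lem:ell}, $M$ stays there in a compact subinterval of $(0,1)$. Let $U=U_1$ where $\eta>h$ and $-d(\eta)<X<0$. Let $U=U_0$ in the rest of $\{X<0\}$.

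\smallskip
\textbf{Step 2}: \emph{the inverse Lagrange transformation.} Put
\[
z(X,\eta)=z_s(\eta)+\int_0^X\frac{e^{-i\theta}}{\cos\chi}(X',\eta)\,\dif X',\qquad\xi+i\zeta=e^{i\alpha}z .
\]
This map is continuous on the closed strip. In particular it is continuous across $\eta=h$, because $W$ is continuous and $d(h)=0$. Clearly $\xi=X+f(\eta)$, and in the variables $(\xi,\eta)$ we have $\partial_\xi\zeta=\tan\chi$. We claim that
\begin{equation}\label{jac}
\partial_\eta\zeta=\frac1{\rho q\cos\chi}
\end{equation}
in each region where $U$ is smooth.

The difference of the two sides of \eqref{jac} is independent of $\xi$ in each region. In the constant regions this is obvious. In the subsonic regions it follows from Lemma \ref{lem:reg} and from \eqref{mass}, which is a consequence of \eqref{main}. In each region, every line $\eta=\text{const}$ ends on $X=0$ or on $X=-d(\eta)$. By \eqref{gap}, these curves are mapped to $z_s(\eta)$ and to $z_I(\eta)$. On them \eqref{jac} is the same as \eqref{flux}. This proves the claim, and with it \eqref{lag}.

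Thus $\zeta$ is a Lipschitz function of $(\xi,\eta)$, and $\partial_\eta\zeta$ lies between two positive constants. So $(\xi,\eta)\mapsto z$ is a bi-Lipschitz homeomorphism of the closed strip onto its image. It is a diffeomorphism on each region of smoothness, and \eqref{fields} holds there. We transport $U$ to the $z$-plane by this map.

\smallskip
\textbf{Step 3}: \emph{the equations and the boundary conditions.} In the subsonic regions, \eqref{main} is equivalent to \eqref{natural}, and $S$ and $B$ are constant on streamlines. So $U$ solves \eqref{euler}. On the curves $z_s$ and $z_I$ the tangent is $Z_j(w)$, the front state is $U_j$, and the back state is the one represented by $w\in\Gamma_j$. Hence \eqref{RH} holds and the pressure increases.

In Cases 2--4 the curve $\{\eta=h,\ X>0\}$ is a $C^1$ streamline across which $\theta$ and $p$ are continuous. So it is a slip line. The entropy jumps across it by $\sigma_0(p_T)-\sigma_1(p_T)$, which is positive by Lemma \ref{lem:ell}.

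By (B1), the line $\eta=0$ is mapped onto the $x$-axis, and by \eqref{jac} the flow lies above this axis. The shock meets the axis at a right angle, because $W(0)=N$.

In Cases 2 and 3, follow the streamline $\eta=1$. It is horizontal until it reaches $z_I(1)=A$. It then has the direction $e^{-i\alpha}$ for $-d(1)<X<X_E$, that is, over the length $d(1)+X_E=\ell$. So it coincides with the wall up to the lip. From there on it is a $C^1$ curve on which $p=p_r$. The same holds in Case 1, with $z_s(1)=A$ and no flap. Reflection in the axis gives a solution of \SP.

\begin{proof}[Proof of Theorem \ref{thm:mach}]
Apply the construction in Cases 2 and 3. In Case 2 we have $X_E=0$, so the reflected shock ends at the lip. In Case 3 we have $d(1)>0$, $X_E>0$ and $W(i)=(\alpha,P_1)$. So the reflected shock ends at an interior point of the flap and is a normal shock there.

The shocks are curved, because $W$ is not constant on $[0,ih]$ or on $[ih,i]$. The free streamline is mapped homeomorphically onto the segment $EO$, so $\theta$ is strictly monotone along it. The bounds on $p$ and the limit at infinity follow from $W(\widehat Q)=\overline D$ and $W(\infty)=O$.
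\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Apply the construction in Case 4. Since $m=\infty$, \eqref{jac} shows that the flow fills the half-plane. It is a Mach reflection of height $1$, and $W(\infty)=(0,p_R)$. The domain $D$ has no slit, so $W(i\eta)$ moves strictly monotonically along $\Gamma_0$ for $\eta<1$ and along $\Gamma_1$ for $\eta>1$. Hence the tangents of the two shocks turn strictly monotonically. The other heights are obtained by a dilation of the plane.
\end{proof}

\subsection{The flat nozzle}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
For $p_r=P_0$ the normal shocks are solutions. For $p_0^s<p_r<P_0$, the construction in Case 1 gives a symmetric transonic shock solution, which is smooth across the axis by Lemma \ref{lem:reg}. It remains to examine an arbitrary transonic shock solution.

\smallskip
\textbf{Step 1}: \emph{the argument principle.} Take the continuous branch of $\theta$ with $|\theta|<\frac\pi2$ on the shock. Then $W=\theta+ip$ is continuous on the closure of $\mathcal D_+$ in the sphere. By (T3), $k$ and $\kappa=k/(\gamma pM^2)$ lie between positive constants. So \eqref{CR} gives $W_{\bar z}=\nu W_z$ with $\sup|\nu|<1$.

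By (Q1) and the Riemann mapping theorem, $W=g\circ\Phi$. Here $\Phi$ is a quasiconformal map of $\mathcal D_+$ onto $\mathbb D$ which extends to a homeomorphism of the closures, and $g$ is holomorphic in $\mathbb D$ and continuous on $\overline{\mathbb D}$.

Let $\Xi$ be the union of the subsonic arc of $\Gamma_0$ and the lines $\theta=0$ and $p=p_r$. This set is nowhere dense, and it contains the closed curve $W(\partial\mathcal D_+)$. The winding number of the curve about a point $w\notin\Xi$ equals the number of preimages of $w$, counted with multiplicity. In particular it is never negative. If it vanishes for all such $w$, then $W$ is constant by the open mapping theorem.

\smallskip
\textbf{Step 2}: \emph{the winding numbers.} We assign a type $e\in\{-1,0,1\}$ to each end of the shock. If $W=N$ there, put $e=0$. This is the case whenever the end lies on the wall upstream of the lip. If $W\ne N$, the end is at the lip, so $p_0^s<p_r<P_0$ and $W=(e\,\delta_0(p_r),p_r)$ with $e=\pm1$. Let $e_-$ and $e_+$ be the types of the lower and the upper end.

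Let $c_0$ be the segment from $N$ to $O=(0,p_r)$. Let $c_{\pm1}$ be the path that follows $\Gamma_0$ from $N$ to $(\pm\delta_0(p_r),p_r)$, and then the line $p=p_r$ to $O$. Each of the three parts of $\Xi$ is a simple arc, so a path in it is determined up to homotopy by its end points. Hence $W(\partial\mathcal D_+)$ is homotopic within $\Xi$ to $c_{e_-}$ followed by the reverse of $c_{e_+}$. There are four possibilities.

(a) $e_->e_+$. The curve is a clockwise Jordan curve, which Step 1 excludes.

(b) $e_-=e_+$. Then $W$ is constant. If the common type were $\pm1$, the shock would be straight and oblique, and could not join the two lips. So $W\equiv N$. Then $p_r=P_0$, and the solution is a normal shock.

(c) $(e_-,e_+)=(0,1)$. Then $p_r<P_0$. The lower end, where $p=P_0$, is therefore not at the lip, and $\varphi(-1)<0=\varphi(1)$. On the other hand, the winding number vanishes in $\{\theta<0\}$, and the nonconstant map $W$ is open. So $\theta\ge0$ everywhere. By \eqref{Z}, $\varphi'=\Rea Z_0\le0$, a contradiction. The case $(-1,0)$ is excluded in the same way.

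(d) $(e_-,e_+)=(-1,1)$. Then $p_0^s<p_r<P_0$ and $\varphi(\pm1)=0$. No part of the walls bounds $\mathcal D_+$, so $W(\partial\mathcal D_+)$ does not meet the open set
\[
C=\{p_r<p<P_0,\ |\theta|<\delta_0(p)\}.
\]
The winding number is one in $C$ and zero outside $\overline C$. Since $g$ is open, it maps $\mathbb D$ conformally onto the Jordan domain $C$. Thus $W$ is a homeomorphism of the closures. As $y$ increases, the state behind the shock moves strictly monotonically along $\Gamma_0$ from $(-\delta_0(p_r),p_r)$ to $(\delta_0(p_r),p_r)$. By \eqref{Z}, $\varphi'$ is strictly decreasing.

\smallskip
Only (b) and (d) can occur, and this proves the theorem.
\end{proof}

\subsection{Admissible data}

\begin{lem}\label{lem:data}
Let $\gamma>1$. For every $M_0>\sqrt{(\gamma+3)/2}$, the conditions {\rm(H1)}, {\rm(H2)} and $\delta_0(p_r)<\alpha$ hold on a nonempty open set of pairs $(\alpha,p_r)$. The assumptions of Theorem \ref{thm:plane} hold on a nonempty open set of pairs $(M_0,\alpha)$.
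\end{lem}

\begin{proof}
The incident shock is isentropic to first order in $p_1-p_0$. For fixed $S$ and $B$ one has $\partial_p(pM^2)=(M^2-2)/\gamma$. Therefore
\begin{equation}\label{dP}
\frac{\dif P_1}{\dif p_1}\Big|_{p_1=p_0}=\frac{2M_0^2-\gamma-3}{\gamma+1}.
\end{equation}

Let $2M_0^2>\gamma+3$. For $p_1$ close to $p_0$ we have $P_1>P_0>\Pi_0(\alpha)$. As $p_1\to p_0^s$, we have $P_1\to p_0^s$, while $\Pi_0(\alpha)>p_0^d>p_0^s$. So there is a first value of $p_1$ at which $P_1=\Pi_0(\alpha)$. For slightly smaller values,
\[
\max\{p_0^d,p_1^d\}<\Pi_0(\alpha)<P_1<P_0<P^* .
\]
On the interval $[\Pi_0(\alpha),P_1]$ the function $\delta_0+\delta_1-\alpha$ is strictly decreasing. It is positive at the left end and negative at the right end. Let $p_T$ be its zero, and take any $p_r\in(\Pi_0(\alpha),p_T)$. Then (H1) holds, and $\delta_0<\alpha$ on $[p_r,P_0]$. So in the quadrant of (H2), $\Gamma_0$ can meet only the branch $\theta=\alpha-\delta_1(p)$ of $\Gamma_1$. It does so exactly at $p=p_T$.

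For the second assertion, fix $1<M'<\sqrt{(\gamma+3)/2}<M''$. Take $\alpha$ so small that it is less than the maximal deflections of both polars for all $M_0\in[M',M'']$. By \eqref{dP} we may also assume that $P_1<P_0$ at $M'$ and $P_1>P_0$ at $M''$. At some intermediate Mach number $P_1=P_0$. There
\[
p_R=\Pi_1(0)<P_0=\Pi_0(0),\qquad\Pi_0(\alpha)<\Pi_1(\alpha).
\]
These inequalities persist for nearby data. They imply that $p_R<P^*$ and that the strong arcs meet at a point with $0<\theta_T<\alpha$.
\end{proof}

\end{document}
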